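\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\operatorname{Var}}

\begin{document}

\title[Exact exponents for directed polymers]{Exact exponents for directed polymers with spatial correlation in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Brownian polymer in $\R_+\times\R^d$ in a Gaussian environment whose spatial correlation decays like $|x|^{-\theta}$. For $\theta<2$ and $d\ge2$, Lacoin proved that the volume exponent is at least $3/(4+\theta)$. We show that this bound is sharp for every $\theta<2$ in all sufficiently large finite dimensions. More precisely, if $2-\theta\ge Cd^{-1/3}(\log d)^{4/3}$, then at every temperature the volume exponent equals $3/(4+\theta)$ and the fluctuation exponent equals $(2-\theta)/(4+\theta)$. No assumption is added to those of the lower bound. The estimates are sharp up to a logarithm in general, and up to constants when the covariance is a scale mixture of finite-range kernels.
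\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and description of the model}

A directed polymer in a strongly disordered environment is expected to wander further than Brownian motion, and its free energy to fluctuate less than a sum of independent terms. The exponents that measure these effects are known for very few models that are not exactly solvable. We determine them for the Brownian polymer of Rovira and Tindel \cite{RT} when the spatial correlation decays as a power and the dimension is large.

Let $\omega$ be a centered Gaussian field on $\R_+\times\R^d$, with law $\bP$ and expectation $\bE$, such that
\[
\bE[\omega(t,x)\omega(s,y)]=(t\wedge s)Q(x-y).
\]
As in \cite{L}, the covariance function $Q$ is continuous and nonnegative, $Q(0)=1$, and for some $\theta>0$
\begin{equation}\label{decay}
Q(x)\asymp|x|^{-\theta}\qquad\text{as }|x|\to\infty .
\end{equation}
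The energy $H_t(B)=\int_0^t\omega(\dd s,B_s)$ is the centered Gaussian process, indexed by continuous paths, with covariance $\int_0^tQ(B^1_s-B^2_s)\,\dd s$. Writing $P$ for the Wiener measure, the partition function and the polymer measure at inverse temperature $\beta>0$ are
\[
Z_t=P\big[e^{\beta H_t}\big],\qquad \dd\mu_t=Z_t^{-1}e^{\beta H_t}\,\dd P .
\]

\subsection{Superdiffusivity}

The fluctuation exponent $\chi$ and the volume exponent $\xi$ are defined informally by $\var\log Z_t\approx t^{2\chi}$ and by $\max_{s\le t}|B_s|\approx t^\xi$ under $\mu_t$. Moving to distance $\ell$ costs $\ell^2/t$, while the part of the environment that varies on scale $\ell$ offers a gain of order $(t\ell^{-\theta})^{1/2}$. Balancing the two gives
\begin{equation}\label{flory}
\chi=\frac{2-\theta}{4+\theta},\qquad \xi=\frac3{4+\theta}.
\end{equation}
These values were predicted by Medina, Hwa, Kardar and Zhang \cite{MHKZ}; see also \cite{MP}. They should be correct as long as they exceed the exponents of a short-range environment. The difficulty is to show that the small scales of the environment do not produce larger fluctuations. The closest results in the literature are the following.
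\begin{itemize}
\item Lacoin \cite[Theorem 1.6]{L} proved that, for $d\ge2$, $\theta<2$ and every $\beta>0$,
\begin{equation}\label{lacoin}
\lim_{\eps\to0}\liminf_{t\to\infty}\bE\mu_t\Big(\max_{s\le t}|B_s|\ge\eps t^{3/(4+\theta)}\Big)=1 .
\end{equation}
He also obtained $\xi\le3/4$, by the method of M\'ejane \cite{M}, and $\chi\ge(1-\theta\xi)/2$.
\item Ben Arous and Kivimae \cite{BAK} found the value $\xi=3/(4+\theta)$ for all $\theta<2$ in a discrete-time variant with covariance of the form $(1+|x|^2)^{-\theta/2}$. They send the dimension to infinity before the length of the polymer, so their result does not apply to a fixed $d$.
\item Exact exponents are known for some Poissonian potentials with unbounded traps \cite{L2}, and for minimal surfaces in environments whose increments grow with the distance \cite{DEP}.
\item For rotationally invariant first-passage percolation, $\chi<1/2$ was obtained by induction on scales in \cite{BSS,ABR}.
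\end{itemize}

\subsection{Presentation of the main results}

Throughout the paper $d\ge2$ and
\[
\chi_d:=Kd^{-1/3}(\log d)^{4/3},
\]
where $K$ is a large absolute constant. We call $Q$ a \emph{finite-range mixture} if
\[
Q(x)=\int_0^\infty q(x/r)\,\varpi(\dd r),
\]
where $\varpi$ is a probability measure on $(0,\infty)$ and $q$ is a continuous nonnegative covariance function, supported in the unit ball, with $q(0)=1$. The choice $\varpi(\dd r)=\theta r^{-1-\theta}\mathbf 1_{\{r\ge1\}}\dd r$ gives an example satisfying \eqref{decay}.

\begin{theorem}\label{main}
Assume \eqref{decay} with $0<\theta\le2-6\chi_d$, let $\beta>0$, and define $\chi,\xi$ by \eqref{flory}. There are $c,C>0$, depending on $d,\beta,Q$, such that for $t\ge2$
\[
c\,t^{2\chi}(\log t)^{-\theta/(4+\theta)}\le\var\log Z_t\le C\,t^{2\chi}(\log t)^{4/(4+\theta)} .
\]
Moreover,
\[
\lim_{\eps\to0}\liminf_{t\to\infty}\bE\mu_t\Big(\eps t^\xi\le\max_{s\le t}|B_s|\le\eps^{-1}t^\xi(\log t)^{1/(4+\theta)}\Big)=1 .
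\]
If $Q$ is a finite-range mixture, all the logarithms can be removed.
\end{theorem}

\begin{rem}
Since $\chi_d\to0$, every $\theta<2$ is covered once $d\ge d_0(\theta)$, with $d_0$ independent of $\beta$ and $Q$. No larger range of $\theta$ is possible, because for $\theta>2$ the value of $\chi$ in \eqref{flory} is negative.
\end{rem}

The upper bounds come from the next statement, which holds for every $\theta$.

\begin{theorem}\label{upper}
Let $\beta,\theta>0$ and assume only that $Q(x)\le C_Q|x|^{-\theta}$. Set $\bar\chi=\max\{\frac{2-\theta}{4+\theta},\chi_d\}$ and
\begin{equation}\label{lambda}
\lambda(t)=\kappa\,t^{-\bar\chi}(\log et)^{-2/(4+\theta)},\qquad t\ge1 .
\end{equation}
There are $\kappa,C>0$, depending on $d,\beta,Q$, such that for all $t,u\ge1$
\[
\bE\,e^{\lambda(t)(\log Z_t-\bE\log Z_t)}\le C,\qquad \var\log Z_t\le\frac C{\lambda(t)^2},\qquad
\bE\mu_t\Big(\max_{s\le t}|B_s|^2\ge\frac{ut}{\lambda(t)}\Big)\le\frac C{u^2}.
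\]
For a finite-range mixture, the logarithm in \eqref{lambda} can be removed.
\end{theorem}

\begin{rem}
We do not reach the conjectured range at fixed $d$. The short-range exponent $\chi$ is believed to be of order $1/d$ (see \cite{KK}), which suggests that $\chi_d$ can be replaced by $C/d$. Our constant $K$ is large, and the results give nothing new in low dimension.
\end{rem}

\begin{rem}
Several tools are borrowed. The use of shears goes back to \cite{M,L}, and an induction on an exponential moment also appears in \cite{ABR}. Lemma \ref{basic}(ii) is due to Chen \cite{C}. The functional $\cT(I)$ of Section \ref{tworep} is the one that defines the spectral sample in noise sensitivity \cite{GPS}. Lemma \ref{decouple} combines Kahane's comparison \cite{Ka} with a two-level functional of the kind used by Guerra \cite{G}. The step that uses the dimension is Proposition \ref{key}.
\end{rem}

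The rest of the paper has three parts.
\begin{itemize}
\item Section \ref{prep} contains estimates for polymers with arbitrary boundary conditions.
\item Section \ref{tworep} compares two replicas whose environments agree on a given set of times.
\item Section \ref{final} carries out the induction on scales and proves Theorems \ref{main} and \ref{upper}.
\end{itemize}
In Sections \ref{prep} and \ref{tworep}, $C,C_0,C_1,\dots$ are absolute constants and $D$ denotes constants that depend only on $d$.

\section{Polymers with arbitrary boundary conditions}\label{prep}

\subsection{Exponential moments of the free energy}

A \emph{boundary condition} on $[0,T]$ is the law $\pi$ of a path $B=a+b$, where $a$ is an affine function with an arbitrary law and $b$ is an independent standard Brownian bridge from $0$ to $0$. The Wiener measure is an example. We write
\[
Z=\pi\big[e^{\beta H_T}\big],\qquad F=\log Z,\qquad \dd\mu=Z^{-1}e^{\beta H_T}\dd\pi,
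\]
and, for $\lambda>0$,
\[
\Lambda_\pi(\lambda)=\log\bE\,e^{\lambda(F-\bE F)},\qquad \Lambda_T(\lambda)=\sup_\pi\Lambda_\pi(\lambda).
\]
Given the path outside a subinterval, the path inside is a Brownian bridge under $\pi$. Hence, once the environment outside the subinterval is fixed, $Z$ is a constant times the partition function of that subinterval for some boundary condition, and the restriction of $\mu$ is the associated polymer measure.

One can expand $H_T(B)=\sum_kg_k\phi_k(B)$, with independent standard Gaussian variables $g_k$ and $\sum_k\phi_k(B)^2=T$. Then $F$ is a convex and $\beta\sqrt T$-Lipschitz function of $(g_k)$. Gaussian identities are applied to finite sums first and extended by passing to the limit.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] $\Lambda_T(\lambda)\le\beta^2T\lambda^2/2$.
\item[(ii)] The function $\Lambda_\pi(\lambda)/\lambda^2$ is nondecreasing on $(0,\infty)$ and is at least $\frac12\var F$.
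\item[(iii)] Let $I\subset[0,T]$ be a union of nonoverlapping intervals of lengths $T_1,\dots,T_k$, and let $\bar F=\bE[F\mid\omega_{I^c}]$, where $\omega_{I^c}$ stands for the increments of $\omega$ outside $I$. Then
\[
\bE\big[e^{\lambda(F-\bar F)}\mid\omega_{I^c}\big]\le\exp\sum_l\Lambda_{T_l}(\lambda).
\]
In particular, $\Lambda_T\le2\Lambda_{T/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Gaussian concentration. For (ii), regard $F$ as a function of $W_1$, with $W$ a Brownian motion. The Bou\'e--Dupuis formula \cite{BD}, with the drift written as $\lambda u$, reads
\[
\frac1\lambda\log\bE\,e^{\lambda F}=\sup_u\bE\Big[F\Big(W_1+\lambda\int_0^1u_s\,\dd s\Big)-\frac\lambda2\int_0^1|u_s|^2\,\dd s\Big],
\]
where $u$ ranges over adapted square-integrable processes. The right side is a supremum of convex functions of $\lambda$. So $\Lambda_\pi(\lambda)/\lambda$ is convex. It vanishes at $0$ with slope $\frac12\var F$, which gives (ii).

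For (iii), reveal the $k$ intervals one after another. The $l$th martingale increment is the average, over the environment in the later intervals, of $F$ minus its mean over the environment in the $l$th interval. By Jensen's inequality, its conditional exponential moment is at most $e^{\Lambda_{T_l}(\lambda)}$.
\end{proof}

\subsection{Shears and the kinetic energy}

A \emph{shear} is an absolutely continuous $v:[0,T]\to\R^d$ with $v_0=v_T=0$ and $\|v\|^2:=\int_0^T|\dot v|^2<\infty$. Set $J_v=\int_0^T\dot v\cdot\dd B$, which depends on $B$ only through $b$. For a real-valued shear $\psi$, the variable $J_\psi=\int_0^T\dot\psi\,\dd B$ takes values in $\R^d$. Define
\[
Z^v=\pi\big[e^{\beta H_T+J_v-\|v\|^2/2}\big],
\]
and let $\mu^v$ be the corresponding probability measure on paths.

The field $\omega^v(\dd s,x)=\omega(\dd s,x+v_s)$ has the same law as $\omega$. By the Cameron--Martin formula,
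\begin{equation}\label{shear}
Z^v(\omega)=Z(\omega^v),\qquad\text{and $B-v$ has law $\mu(\omega^v)$ under $\mu^v(\omega)$.}
\end{equation}
For $\lambda\in(0,1]$ we consider the probability measure on paths
\[
\bP_\lambda(A)=\frac{\bE[Z^\lambda\mu(A)]}{\bE[Z^\lambda]} .
\]

\begin{lemma}\label{kinetic}
Let $\lambda\in(0,1]$, and let $\psi$ be a real-valued shear with $\|\psi\|=1$.
\begin{itemize}
\item[(i)] For $u\ge0$, $\bP_\lambda\big(\sqrt\lambda\,|J_\psi|\ge\sqrt d+u\big)\le e^{-u^2/2}$.
\item[(ii)] For $u\ge d$, with $\bP_\lambda$-probability at least $1-e^{-u}$,
\[
\lambda|b_r-b_s|^2\le C|r-s|\Big(u+\log\frac T{|r-s|}\Big)\qquad\text{for all }r\ne s\text{ in }[0,T].
\]
When $\pi=P$, the same holds with $B$ in place of $b$.
\item[(iii)] If $\psi$ is supported in an interval of length $T'$ and $\lambda\le\lambda'\le1$, then for $u\ge0$
\[
\bP_\lambda\big(\sqrt{\lambda'}\,|J_\psi|\ge\sqrt d+u\big)\le\exp\Big(\frac\lambda{\lambda'}\Big(\Lambda_{T'}(\lambda')-\frac{u^2}2\Big)\Big).
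\]
\end{itemize}
\end{lemma}

\begin{proof}
By Jensen's inequality, $\mu[e^{\lambda J_v}]\le\mu[e^{J_v}]^\lambda=e^{\lambda\|v\|^2/2}(Z^v/Z)^\lambda$. Together with \eqref{shear}, this gives
\[
\bP_\lambda\big[e^{\lambda J_v}\big]\le e^{\lambda\|v\|^2/2}.
\]
Thus $X=\sqrt\lambda J_\psi$ satisfies $\bP_\lambda[e^{y\cdot X}]\le e^{|y|^2/2}$ for all $y\in\R^d$. Averaging over a Gaussian $y$ gives $\bP_\lambda[e^{\alpha|X|^2/2}]\le(1-\alpha)^{-d/2}$ for $0\le\alpha<1$. Therefore
\[
\bP_\lambda(|X|^2\ge xd)\le e^{-d(x-1-\log x)/2}\qquad\text{for }x\ge1,
\]
and $x=(1+u/\sqrt d)^2$ yields (i).

The increment $b_r-b_s$ is of the form $J_\varphi$ with $\|\varphi\|^2\le|r-s|$. Apply (i) to the $2^k$ dyadic increments of generation $k$, with $\sqrt{2(u+2k+1)}$ in place of $u$. A union bound and dyadic chaining give (ii). If $\pi=P$, the condition $v_T=0$ is not needed in \eqref{shear}, and the argument applies to $B$.

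For (iii), call the event $A$ and condition on the environment outside the interval. Write $\bE'$ for the conditional expectation. By Jensen's inequality, and by (i) at $\lambda'$ for the induced boundary condition,
\[
\bE'[Z^\lambda\mu(A)]\le\bE'[Z^{\lambda'}\mu(A)]^{\lambda/\lambda'}
\le e^{\lambda\bE'F}\exp\Big(\frac\lambda{\lambda'}\Big(\Lambda_{T'}(\lambda')-\frac{u^2}2\Big)\Big).
\]
Finally, $e^{\lambda\bE'F}\le\bE'[Z^\lambda]$.
\end{proof}

\section{Two replicas with a partly common environment}\label{tworep}

To bound $\Lambda_\pi(\lambda)$, we write $Z^\lambda$ as a product of two factors $Z^{\lambda/2}$ and make their environments independent on a growing set of times. Here is an outline of one step.
\begin{itemize}
\item We apply a small random shear to the second replica. By convexity, this has a small cost.
\item If the two paths still come close at three well-separated times, their second differences at these times are nearly equal.
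\item By Lemma \ref{kinetic}(iii), the normalized second difference of the first path has squared norm a little below $d/\lambda$. This is where high dimension is used. Sharing such a second difference costs more than the convexity bound allows.
\item Hence the paths come close only within two short intervals. At all other times their environments can be made independent at a bounded cost.
\end{itemize}

\subsection{The two-replica functional}

Fix $T$, $\pi$ and $\lambda\in(0,1]$, and put $p=\lambda/2$. For a finite union of intervals $I\subset[0,T]$, let $\bE_I$ be the expectation over two copies $\omega^1,\omega^2$ of the environment whose increments are equal on $I$ and independent outside $I$. Given a shear $v$, we abbreviate
\[
Z_1=Z(\omega^1),\quad\mu_1=\mu(\omega^1),\quad Z_2=Z^v(\omega^2),\quad\mu_2=\mu^v(\omega^2),
\]
and we set
\[
\cT(I,v)=\bE_I\big[(Z_1Z_2)^p\big],\qquad\cT(I)=\cT(I,0).
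\]
In particular,
\begin{equation}\label{ends}
\log\frac{\cT([0,T])}{\cT(\emptyset)}=\Lambda_\pi(\lambda)-2\Lambda_\pi(\lambda/2).
\end{equation}

\begin{lemma}\label{propT}
\begin{itemize}
\item[(i)] $e^{\lambda\bE F}\le\cT(I,v)\le\cT(I)\le\bE[Z^\lambda]$.
\item[(ii)] For all shears $v,w$, $\ \frac12\big(\cT(I,v+w)+\cT(I,v-w)\big)\ge e^{-\lambda\|w\|^2/8}\,\cT(I,v)$.
\item[(iii)] With $I$ as in Lemma \ref{basic}(iii), $\cT(I)\le\cT(\emptyset)\exp\sum_l\Lambda_{T_l}(\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\cT(I,v)=\bE\big[\bE[Z^p\mid\omega_I]\,\bE[(Z^v)^p\mid\omega_I]\big]$, and the two factors have the same law by \eqref{shear}. Part (i) follows from the Jensen and Cauchy--Schwarz inequalities.

Shearing both environments by $\mp w/2$ preserves their joint law. Hence
\[
\cT(I,v\pm w)=\bE_I\big[\big(Z^{\mp w/2}(\omega^1)\,Z^{v\pm w/2}(\omega^2)\big)^p\big].
\]
By Jensen's inequality,
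\[
\log Z^{v\pm w/2}\ge\log Z^v\pm\tfrac12\Big(\mu^v[J_w]-\int\dot v\cdot\dot w\Big)-\tfrac18\|w\|^2,
\]
and likewise for the first factor. The terms that are linear in $w$ change sign with $\pm$, so (ii) follows from $\cosh\ge1$.

For (iii), condition on both environments outside $I$. The Cauchy--Schwarz inequality and Lemma \ref{basic}(iii) give $\cT(I)\le\bE[e^{p\bar F}]^2\exp\sum_l\Lambda_{T_l}(\lambda)$. Moreover $\bE[e^{p\bar F}]^2\le\cT(\emptyset)$.
\end{proof}

\subsection{Decoupling paths that stay apart}

\begin{lemma}\label{decouple}
Let $I'\subset I$, let $v$ be a shear, and let $E$ be a set of pairs of paths. Put
\[
\cT(I,v;E)=\bE_I\big[(Z_1Z_2)^p\,\mu_1\otimes\mu_2(E)\big].
\]
\begin{itemize}
\item[(i)] Suppose that $E=\bigcup_{(k,l)\in\cS}A_k\times A_l$, where $A_1,\dots,A_N$ are disjoint and $1\le\log N\le1/\lambda$. Suppose also that $\int_{I\setminus I'}Q(B^1_s-B^2_s)\,\dd s\le\Theta$ on $E$. Then
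\[
\cT(I,v;E)\le\exp\big(1+\beta^2\lambda^2\Theta\log N\big)\,\cT(I').
\]
\item[(ii)] Suppose that $Q$ is a finite-range mixture, and that every pair in $E$ satisfies $|B^1_s-B^2_s|\ge\rho$ for $s\in I\setminus I'$. Then
\[
\cT(I,v;E)\le\exp\big(\beta^2\lambda^2T\varpi((\rho,\infty))\big)\,\cT(I').
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Discard the sets $A_k$ that are $\pi$-null. Let $\gamma=\lambda\log N\in[p,1]$ and
\[
Y_{kl}=Z_1\mu_1(A_k)\,Z_2\mu_2(A_l),\qquad\Phi=\Big(\sum_{(k,l)\in\cS}Y_{kl}^\gamma\Big)^{p/\gamma}.
\]
Then
\[
(Z_1Z_2)^p\,\mu_1\otimes\mu_2(E)\le\Big(\sum_\cS Y_{kl}\Big)^p\le\Phi\le N^{2p/\gamma}(Z_1Z_2)^p=e\,(Z_1Z_2)^p .
\]
Let $\bE^u$ denote the expectation when $\omega^1$ and $\omega^2$ have cross-covariance $uQ$ on $I\setminus I'$, all else being unchanged. Thus $\bE^1=\bE_I$ and $\bE^0=\bE_{I'}$.

Let $w_{kl}$ be the probability weights on $\cS$ proportional to $Y_{kl}^\gamma$. Let $q_{kl}\ge0$ be the mean of $\int_{I\setminus I'}Q(B^1_s-B^2_s)\,\dd s$ under $\mu_1(\cdot\mid A_k)\otimes\mu_2(\cdot\mid A_l)$. Each $\log Y_{kl}$ is a function of $\omega^1$ plus a function of $\omega^2$, so its mixed derivative vanishes. Gaussian interpolation therefore gives
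\[
\frac{\dd}{\dd u}\bE^u[\Phi]=\beta^2p\,\bE^u\Big[\Phi\Big(\gamma\sum w_{kl}q_{kl}-(\gamma-p)\sum w_{kl}w_{k'l'}q_{kl'}\Big)\Big]\le\beta^2p\gamma\Theta\,\bE^u[\Phi].
\]
Integrate over $u\in[0,1]$ and use $\cT(I',v)\le\cT(I')$.

(ii) Write $Q=Q_\rho+Q^\rho$, where $Q_\rho$ collects the scales $r\le\rho$. Both terms are nonnegative covariance functions, $Q_\rho$ vanishes for $|x|\ge\rho$, and $Q^\rho\le\varpi((\rho,\infty))$.

Let $Y=Z_1Z_2\,\mu_1\otimes\mu_2(E)$, so that $\cT(I,v;E)\le\bE_I[Y^p]$. With cross-covariance $uQ_\rho+Q^\rho$ on $I\setminus I'$,
\[
\frac{\dd}{\dd u}\bE^u[Y^p]=\beta^2p\,\bE^u\Big[Y^p\int_{I\setminus I'}\big\langle Q_\rho(B^1_s-B^2_s)-(1-p)Q_\rho(B^1_s-\tilde B^2_s)\big\rangle\dd s\Big]\le0 .
\]
Here $\langle\cdot\rangle$ averages over two independent samples $(B^1,B^2)$ and $(\tilde B^1,\tilde B^2)$ of $\mu_1\otimes\mu_2(\cdot\mid E)$. At $u=0$, bound $Y$ by $Z_1Z_2$ and then remove the cross-covariance $Q^\rho$ in the same way. For $(Z_1Z_2)^p$ the measure is a product, so the logarithmic derivative is at most $\beta^2p^2T\sup Q^\rho$.
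\end{proof}

\subsection{Shrinking the common part of the environment}\label{shrink}

We now fix the parameters of the induction. In this subsection we assume that $\chi_d<1/2$. By taking $K$ large, we may then assume that $d$ exceeds any given absolute constant. Set
\[
L=10^{-7}\chi_d^2d,\qquad n=\lceil2/\chi_d\rceil,
\]
and, for $0\le i<n$,
\[
\eps_i=\frac{\chi_d}{300}\max\{1,\,i-3\log_2d\},\qquad L_i=\frac{C_*(\log d)^3}{\eps_i},
\]
where $C_*$ is an absolute constant chosen in Step 1 below. We have $\sum_iL_i\le CC_*\chi_d^{-1}(\log d)^4$. So, for $K$ large in terms of $C_*$,
\begin{equation}\label{param}
\sum_{i<n}L_i\le\frac L4,\qquad d^{1/3}\le L\le\frac{\eps_i^2d}{100},\qquad\eps_i\le\frac1{100}.
\end{equation}
The function $\lambda(\cdot)$ of \eqref{lambda} satisfies
\begin{equation}\label{ratio}
\lambda(T')\ge(T/T')^{\chi_d}\lambda(T)\qquad\text{for }1\le T'\le T .
\end{equation}

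A \emph{cell of generation $i$} is a dyadic subinterval of $[0,T]$ of length $2^{-i}T$. A set is \emph{$i$-admissible} if it is a union of at most two intervals, each made of one or two consecutive cells of generation $i$.

\begin{proposition}\label{key}
Assume that $Q(x)\le C_Q|x|^{-\theta}$ and that $\kappa$ is small enough, depending only on $d,\beta,Q$. Let $T\ge2^{n+1}$ and suppose that
\begin{equation}\label{hyp}
\Lambda_{T'}(\lambda(T'))\le L\qquad\text{for all }T'\in[1,T/2].
\end{equation}
Take $\lambda=\lambda(T)$ and any boundary condition $\pi$ on $[0,T]$. Then, for every $i<n$ and every $i$-admissible set $I$, there is an $(i+1)$-admissible set $I'$ such that
\[
\cT(I)\le e^{L_i}\,\cT(I').
\]
\end{proposition}

\begin{proof}
We may assume that $I$ is not empty. Write $h=2^{-i}T$ and $\eps=\eps_i$. Choose the integer $m$ with $d^3\le2^m<2d^3$, and put
\[
\delta=2^{-m}h,\qquad\rho=\sqrt{d\delta/\lambda}\le d^{-1}\sqrt{h/\lambda},\qquad\sigma=\frac{200\log d}{\eps d}\le\eps .
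\]
The multiples of $\delta$ are called grid times.

Consider grid times $s_1<s_2<s_3$ in $I$ such that the smaller of the two spacings lies in $[h/2,2h]$. The associated \emph{tent} is the nonnegative shear $\psi$ with $\|\psi\|=1$ that vanishes outside $[s_1,s_3]$ and is affine on $[s_1,s_2]$ and on $[s_2,s_3]$. It satisfies $|\dot\psi|^2\le2/h$. There are at most $d^{10}$ tents.

\medskip\noindent\emph{Step 1: a random shear that acts on all tents.}
Let $V_0\subset L^2[0,T]$ be the space of mean-zero functions that are constant on each cell of $I$ and on each component of $[0,T]\setminus I$. For $1\le k\le m$, let $V_k$ be spanned by the Haar functions of the dyadic intervals of length $2^{1-k}h$ contained in $I$. These spaces are orthogonal and $\dim V_k\le6\cdot2^k$. Let $\Pi_k$ be the projection on $V_k$.

The derivative of a tent lies in $\bigoplus_kV_k$ and has at most three nonzero Haar coefficients at each level. Hence $\|\Pi_k\dot\psi\|_2^2\le C_12^{-k}$ for $0\le k\le m$.

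Let $v$ be the random shear whose derivative has $d$ independent centered Gaussian coordinates, each with covariance
\[
\Sigma=\frac{C_1(m+1)\sigma}\lambda\sum_{k=0}^m2^{-k}\Pi_k .
\]
We write $\mathrm E$ for the expectation over $v$. We choose $C_*\ge1$ so that
\[
\lambda\,\mathrm E\|v\|^2\le6C_1(m+1)^2\sigma d\le L_i/2 .
\]
For every tent, $\langle\dot\psi,\Sigma^{-1}\dot\psi\rangle\le\lambda/\sigma$, and therefore $\Sigma\ge(\sigma/\lambda)\,\dot\psi\otimes\dot\psi$. So for each tent we can write, on a larger probability space,
\begin{equation}\label{split}
v=v'+\zeta\psi,
\end{equation}
where $v'$ is a centered Gaussian shear and $\zeta\in\R^d$ is an independent centered Gaussian vector with covariance $(\sigma/\lambda)\mathrm{Id}$.

Set $\bar\cT=\mathrm E[\cT(I,v)]$. Lemma \ref{propT}(ii), the symmetry of $v$ and $\zeta$, and Jensen's inequality give
\begin{equation}\label{lowerT}
\bar\cT\ge e^{-L_i/2}\,\cT(I),\qquad\bar\cT\ge e^{-\sigma d/8}\,\mathrm E[\cT(I,v')].
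\end{equation}

\medskip\noindent\emph{Step 2: exceptional events.}
Let $\bQ$ be the law of $(v,\omega^1,\omega^2,B^1,B^2)$ obtained by weighting $\mathrm E\,\bE_I$ with $(Z_1Z_2)^p/\bar\cT$ and then sampling $(B^1,B^2)$ from $\mu_1\otimes\mu_2$.

By \eqref{hyp}, \eqref{ratio} and Lemma \ref{basic}, $\Lambda_T(\lambda)\le2L$. Lemma \ref{propT}(i) then gives $\bE[Z^\lambda]/\bar\cT\le e^{2L}$. By the Cauchy--Schwarz inequality and \eqref{shear}, for every set of paths $A$,
\begin{equation}\label{transfer}
\bQ(B^1\in A)\le e^{2L}\,\bP_\lambda(A)^{1/2},\qquad\bQ(B^2-v\in A)\le e^{2L}\,\bP_\lambda(A)^{1/2}.
\end{equation}
Similarly, the probability of an event that involves only $v,v',\zeta$ is multiplied by at most $e^{2L}$ under $\bQ$.

The eigenvalues of $\lambda\Sigma$ are at most $1$, and $\lambda\mathrm E\|v\|^2\le\eps^2d/100$. Gaussian concentration thus shows that each of the inequalities
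\begin{equation}\label{smallv}
\sqrt\lambda\,\|v\|\le\eps\sqrt d,\qquad\sqrt\lambda\,\|v'\|\le\eps\sqrt d,\qquad\sqrt\lambda\,|\zeta|\le\eps\sqrt d
\end{equation}
fails with $\bQ$-probability at most $e^{2L-\eps^2d/8}\le e^{-L}$.

Call a path $B=a+b$ \emph{regular} if
\[
|b_r-b_s|\le C_0\,\rho\,\max\{1,|r-s|/\delta\}^{1/2}\qquad\text{for all }r,s\in[0,T].
\]
We have $\log(T/\delta)\le n+m\le d$. Hence Lemma \ref{kinetic}(ii) with $u=d$, together with \eqref{transfer} and the first bound in \eqref{smallv}, shows that for $C_0$ large
\begin{equation}\label{regular}
\bQ(B^1\text{ and }B^2\text{ are regular})\ge3/4 .
\end{equation}

We next claim that, for every tent $\psi$,
\begin{equation}\label{contract}
\bQ\big(\sqrt\lambda\,|J_\psi(B^1)|>(1-2\eps)\sqrt d\big)\le e^{-L}.
\end{equation}
If the longer side of $\psi$ exceeds $2d^2h$, shorten it to that length and normalize again. Otherwise leave $\psi$ unchanged. The resulting shear $\psi'$ satisfies $\|\psi-\psi'\|\le C/d$ and is supported in an interval of length $T'=\min\{T,4d^2h\}$.

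By \eqref{ratio} and the definition of $\eps_i$, we have $\lambda':=(1+10\eps)\lambda\le\lambda(T'/2)$. So $\Lambda_{T'}(\lambda')\le2L$ by \eqref{hyp} and Lemma \ref{basic}. Since $(1+\eps)(1+10\eps)^{-1/2}\le1-3\eps$, Lemma \ref{kinetic}(iii) with $u=\eps\sqrt d$ gives
\[
\bP_\lambda\big(\sqrt\lambda\,|J_{\psi'}|>(1-3\eps)\sqrt d\big)\le e^{-40L}.
\]
By Lemma \ref{kinetic}(i), $\sqrt\lambda\,|J_{\psi-\psi'}|\le2C/\sqrt d\le\eps\sqrt d$ except with $\bP_\lambda$-probability $e^{-d/2}$. Now \eqref{contract} follows from \eqref{transfer}.

\medskip\noindent\emph{Step 3: the replicas do not share a second difference.}
For a tent $\psi$ and an absolute constant $C_2$, to be fixed in Step 4, consider the event
\[
R_\psi=\big\{|J_\psi(B^1)-J_\psi(B^2)|\le C_2/(d\sqrt\lambda)\big\}.
\]
We prove that
\begin{equation}\label{norigid}
\bQ\Big(\bigcup_\psi R_\psi\Big)\le\frac14 .
\end{equation}
Fix $\psi$, use the decomposition \eqref{split}, and set $y=J_\psi(B^1)-\int\dot v'\dot\psi\in\R^d$. By \eqref{smallv} and \eqref{contract}, outside an event of $\bQ$-probability $3e^{-L}$,
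\begin{equation}\label{good}
\lambda|y|^2\le(1-\eps)d\qquad\text{and}\qquad\lambda|\zeta|^2\le d .
\end{equation}
We have
\[
J_v-\tfrac12\|v\|^2=J_{v'}-\tfrac12\|v'\|^2+\zeta\cdot\Big(J_\psi-\int\dot v'\dot\psi\Big)-\tfrac12|\zeta|^2 .
\]
Fix $B^1$ and regard $R_\psi$ as a set of paths $B^2$. On \eqref{good} we obtain
\[
Z_2^p\,\mu_2(R_\psi)\le\big(Z_2\,\mu_2(R_\psi)\big)^p\le e\,Z^{v'}(\omega^2)^p\exp\Big(\frac\lambda2\zeta\cdot y-\frac\lambda4|\zeta|^2\Big),
\]
where the factor $e$ absorbs the error $p|\zeta|C_2/(d\sqrt\lambda)\le C_2/\sqrt d$.

Neither $y$ nor the weight $Z_1^p\mu_1(\dd B^1)$ depends on $\zeta$. We can thus integrate over $\zeta$ first. When $\lambda|y|^2\le(1-\eps)d$,
\begin{align*}
\mathrm E_\zeta\exp\Big(\frac\lambda2\zeta\cdot y-\frac\lambda4|\zeta|^2\Big)
&=\Big(1+\frac\sigma2\Big)^{-d/2}\exp\Big(\frac{\sigma\lambda|y|^2}{8(1+\sigma/2)}\Big)\\
&\le\exp\Big(-\frac{\sigma d}8-\frac{\eps\sigma d}8+\frac{\sigma^2d}{16}\Big).
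\end{align*}
Integrating the remaining variables produces at most $\mathrm E[\cT(I,v')]$. Comparing with the second bound in \eqref{lowerT}, and using $\sigma\le\eps$, we find
\[
\bQ(R_\psi)\le3e^{-L}+e^{1-\eps\sigma d/16}\le3e^{-L}+e\,d^{-12}.
\]
Summing over the tents proves \eqref{norigid}.

\medskip\noindent\emph{Step 4: the paths come close only within two short intervals.}
To apply Lemma \ref{decouple}(i), we sort the regular paths into finitely many classes. The endpoints under $\pi$ are arbitrary, so we record them only modulo a large lattice.

Tile $\R^d$ by cubes of side $\rho/\sqrt d$. Let $\Gamma$ be a multiple of this side lying in $[DT\rho,2DT\rho]$, with $D$ large. Two regular paths are in the same class if their bridge parts lie in the same cube at each grid time, and their values at times $0$ and $T$ lie in the same cubes modulo $\Gamma\Z^d$. The ratio $T/\delta$ is bounded in terms of $d$. Hence the number $N$ of classes satisfies $\log N\le D\log(eT)$, for another constant $D$.

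Choose a representative in each class. For two classes $A_k,A_l$, let $\eta_{kl}$ be the difference of their representatives, corrected by an affine function with endpoints in $\Gamma\Z^d$ so that its own endpoints lie in $[-\Gamma/2,\Gamma/2]^d$. For $(B^1,B^2)\in A_k\times A_l$ we then have
\begin{equation}\label{lift}
\sup_{[0,T]}\big|B^1-B^2-\eta_{kl}-a'\big|\le C_3\rho,
\end{equation}
for some affine function $a'$ with endpoints in $\Gamma\Z^d$. Say that a cell of generation $i+1$ contained in $I$ is \emph{touched} by $(k,l)$ if $|\eta_{kl}|\le(C_3+1)\rho$ at some time in that cell.

Suppose that three pairwise nonadjacent cells are touched. Then $|\eta_{kl}|\le C\rho$ at two times that are at least $\delta$ apart. By regularity, the affine part of $\eta_{kl}$ has slope at most $C\rho/\delta$. So $|\eta_{kl}|\le C\rho$ also at three grid times, one in each of the three cells. Two of these times lie in the same interval of $I$, so the three times define a tent $\psi$. The functional $J_\psi$ vanishes on affine functions. It is a combination of the values at these three times, with coefficients at most $C/\sqrt h$. By \eqref{lift},
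\[
|J_\psi(B^1)-J_\psi(B^2)|\le C\rho/\sqrt h\le C_2/(d\sqrt\lambda),
\]
for a suitable $C_2$. In other words, $R_\psi$ occurs.

If there are no three such cells, all touched cells lie in an $(i+1)$-admissible set $I'\subset I$. To see this, cover the leftmost touched cell together with the next cell of $I$ if it is adjacent, and repeat once.

For each of the at most $2^8$ possible sets $I'$, let $E(I')$ be the union of the products $A_k\times A_l$ whose touched cells all lie in $I'$. By \eqref{regular} and \eqref{norigid},
\begin{equation}\label{half}
\frac12\,\bar\cT\le\sum_{I'}\mathrm E\big[\cT(I,v;E(I'))\big].
\end{equation}

\medskip\noindent\emph{Step 5: decoupling.}
Let $(B^1,B^2)\in E(I')$. If $a'=0$ in \eqref{lift}, then $|B^1-B^2|\ge\rho$ on $I\setminus I'$.

If $a'\ne0$, the affine part of $B^1-B^2$ has an endpoint of norm at least $\Gamma/4$. The bridge parts are bounded by $C_0\rho\sqrt{T/\delta}$. If the constant in the definition of $\Gamma$ is large enough, it follows that $|B^1-B^2|<\rho$ for a total time at most $1$.

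In both cases,
\[
\int_{I\setminus I'}Q(B^1_s-B^2_s)\,\dd s\le\Theta:=1+C_QT\rho^{-\theta}.
\]
Now $\rho^2\ge T/(D\lambda)$, and \eqref{lambda} gives
\begin{equation}\label{florycond}
\lambda^{2+\theta/2}\,T^{1-\theta/2}\log(eT)\le\kappa^{2+\theta/2}.
\end{equation}
Therefore, for $\kappa$ small, $\lambda\log N\le1$ and $\beta^2\lambda^2\Theta\log N\le1$, uniformly in $T$. By Lemma \ref{decouple}(i), $\cT(I,v;E(I'))\le e^2\,\cT(I')$ for every $v$. Combining this with \eqref{half} and \eqref{lowerT}, we conclude that
\[
\cT(I)\le2^9e^{2+L_i/2}\max_{I'}\cT(I')\le e^{L_i}\max_{I'}\cT(I').
\]

Finally, suppose that $Q$ is a finite-range mixture and that the logarithm is omitted from \eqref{lambda}. Steps 1--3 are unchanged. In Step 4 we use no classes and define the touched cells directly from $B^1-B^2$. Pairs in $E(I')$ then stay at distance at least $\rho$ on $I\setminus I'$. Since $q\ge1/2$ near the origin, the decay of $Q$ bounds $\varpi((\rho,\infty))$ by a constant times $\rho^{-\theta}$. So Lemma \ref{decouple}(ii) gives the same conclusion, using only \eqref{florycond} without its logarithm.
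\end{proof}

\begin{rem}
Step 5 is the only place where the decay of $Q$ enters. Condition \eqref{florycond} is the balance that leads to \eqref{flory}.
\end{rem}

\section{Fluctuation exponent and volume exponent}\label{final}

\subsection{Proof of Theorem \ref{upper}}

We first show that, for $\kappa$ small and $L=10^{-7}\chi_d^2d$,
\begin{equation}\label{goal}
\Lambda_T(\lambda(T))\le L\qquad\text{for all }T\ge1 .
\end{equation}
If $\chi_d\ge1/2$, this follows from Lemma \ref{basic}(i). Otherwise we use the parameters of Section \ref{shrink}. Lemma \ref{basic}(i) then gives \eqref{goal} for $T\le2^{n+1}$, if $\kappa$ is small. By induction over the dyadic ranges of $T$, it remains to deduce \eqref{goal} at $T\ge2^{n+1}$ from \eqref{hyp}.

Fix $\pi$ and let $\lambda=\lambda(T)$. Apply Proposition \ref{key} $n$ times, starting from the $0$-admissible set $[0,T]$. By \eqref{param}, we obtain an $n$-admissible set $I$ with
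\[
\cT([0,T])\le e^{L/4}\,\cT(I).
\]
The set $I$ consists of at most four cells of length $h=2^{-n}T$, and $\lambda(h)\ge4\lambda$ by \eqref{ratio}. Hence \eqref{hyp} and Lemma \ref{basic}(ii) give $\Lambda_h(\lambda)\le L/16$. By Lemma \ref{propT}(iii), $\cT(I)\le e^{L/4}\cT(\emptyset)$. In view of \eqref{ends},
\[
\Lambda_\pi(\lambda)-2\Lambda_\pi(\lambda/2)\le L/2 .
\]
By Lemma \ref{basic}(ii), the left side is at least $\Lambda_\pi(\lambda)/2$. Taking the supremum over $\pi$ proves \eqref{goal}.

Now take $\pi=P$, $T=t$ and $\lambda=\lambda(t)$. The first bound of the theorem is \eqref{goal}. Lemma \ref{basic}(ii) gives $\var\log Z_t\le2L/\lambda^2$.

For any set of paths $A$ and any $u>0$, Chebyshev's inequality yields
\[
\bE\mu_t(A)\le\bP\big(F\le\bE F-u/\lambda\big)+e^{u-\lambda\bE F}\,\bE\big[Z^\lambda\mu_t(A)\big]
\le\frac{2L}{u^2}+e^{u+L}\,\bP_\lambda(A).
\]
Take $u\ge d$ and $A=\{\max_{s\le t}|B_s|^2\ge C'ut/\lambda\}$, with $C'$ a large absolute constant. Lemma \ref{kinetic}(ii) gives $\bP_\lambda(A)\le e^{-2u}$, and the last bound of the theorem follows. \qed

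\subsection{Proof of Theorem \ref{main}}

When $\theta\le2-6\chi_d$, we have $\bar\chi=\chi$, and $(1+\chi)/2=\xi$. The upper bounds are thus contained in Theorem \ref{upper}. The lower bound on the displacement is \eqref{lacoin}.

It remains to bound the variance from below. This is a quantitative form of the inequality $\chi\ge(1-\theta\xi)/2$ of \cite{L}. Let $\nu_s$ be the law of $B_s$ under $\bE\mu_t$. Projecting $\log Z_t$ on the first Wiener chaos gives
\[
\var\log Z_t\ge\beta^2\int_0^t\iint Q(x-y)\,\nu_s(\dd x)\,\nu_s(\dd y)\,\dd s .
\]
By Theorem \ref{upper}, each $\nu_s$ gives mass at least $1/2$ to the ball of radius $\ell=C\sqrt{t/\lambda(t)}\ge1$, where $C$ does not depend on $s$ or $t$.

By \eqref{decay}, there is $R_0$ such that $Q(x)\ge c\,\ell^{-\theta}$ for $R_0\le|x|\le2\ell$. Also $Q\ge1/2$ near the origin. Covering space by small cubes and applying the Cauchy--Schwarz inequality therefore gives
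\[
\iint Q(x-y)\,\nu_s(\dd x)\,\nu_s(\dd y)\ge c\,\nu_s\otimes\nu_s(|x-y|\le R_0).
\]
Together, these bounds show that the double integral is at least $c'\ell^{-\theta}$. Since $1-\theta\xi=2\chi$,
\[
\var\log Z_t\ge c''t\,\ell^{-\theta}\ge c'''\,t^{2\chi}(\log t)^{-\theta/(4+\theta)} .
\]
For a finite-range mixture, $\ell$ is a constant multiple of $t^\xi$ and no logarithm appears. \qed

\begin{thebibliography}{99}

\bibitem{ABR} S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124 (2026).

\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214 (2026).

\bibitem{BAK} G. Ben Arous and P. Kivimae. Wandering exponents and the free energy of the high-dimensional elastic polymer. arXiv:2605.05631 (2026).

\bibitem{BD} M. Bou\'e and P. Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} \textbf{26} (1998) 1641--1659.

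\bibitem{C} W.-K. Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. Preprint (2023).

\bibitem{DEP} B. Dembin, D. Elboim and R. Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379 (2025).

\bibitem{GPS} C. Garban, G. Pete and O. Schramm. The Fourier spectrum of critical percolation. \emph{Acta Math.} \textbf{205} (2010) 19--104.

\bibitem{G} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} \textbf{233} (2003) 1--12.

\bibitem{Ka} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} \textbf{9} (1985) 105--150.

\bibitem{KK} J. M. Kim and J. M. Kosterlitz. Growth in a restricted solid-on-solid model. \emph{Phys. Rev. Lett.} \textbf{62} (1989) 2289--2292.

\bibitem{L} H. Lacoin. Influence of spatial correlation for directed polymers. \emph{Ann. Probab.} \textbf{39} (2011) 139--175.

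\bibitem{L2} H. Lacoin. Superdiffusivity for Brownian motion in a Poissonian potential with long range correlation II: upper bound on the volume exponent. arXiv:1107.1106 (2011).

\bibitem{MHKZ} E. Medina, T. Hwa, M. Kardar and Y.-C. Zhang. Burgers equation with correlated noise: renormalization-group analysis and applications to directed polymers and interface growth. \emph{Phys. Rev. A} \textbf{39} (1989) 3053--3075.

\bibitem{M} O. M\'ejane. Upper bound of a volume exponent for directed polymers in a random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{40} (2004) 299--308.

\bibitem{MP} M. M\'ezard and G. Parisi. Replica field theory for random manifolds. \emph{J. Physique I} \textbf{1} (1991) 809--836.

\bibitem{RT} C. Rovira and S. Tindel. On the Brownian-directed polymer in a Gaussian random environment. \emph{J. Funct. Anal.} \textbf{222} (2005) 178--201.

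\end{thebibliography}

\end{document}
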